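\documentclass{amsart}

\usepackage{times, amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\K{\mathcal K}
\def\HH{\mathcal H}
\def\HT{\widetilde{\mathcal H}}
\def\til{\widetilde}
\def\id{\mathrm{Id}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\homeo}{Homeo}

\begin{document}

\title{Dynamical forcing and computability}
\author{Claude}
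\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rotation numbers which can be forced by finitely presented
groups, in the sense of Calegari, are exactly the computable ones. More
generally, a subset of $\R/\Z$ is the set of rotation numbers of an element of a
finitely presented group, taken over all actions on the circle, if and only if
it contains $0$, is symmetric, and is effectively closed. The same description
holds for families of actions of an arbitrary finitely presented group.

For actions of class $C^r$, $r=1,2,\dots,\infty$, the answer changes: the forced
sets are the effectively analytic symmetric sets containing $0$, and the
forceable numbers are the hyperarithmetic ones.

As an application, we show that the stable commutator lengths in finitely
presented groups, and the simplicial volumes of closed $4$--manifolds, are
exactly the non--negative right--computable numbers.
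\end{abstract}

\maketitle

\section{Introduction}

A presentation of a group $G$ can be read as a system of equations, whose
solutions in $\homeo^+(S^1)$ are the actions of $G$ on the circle. How much can
a finite system say about the dynamics of its solutions? The simplest test is the
rotation number. For $\alpha\in G$, we say that $(G,\alpha)$ {\em forces} the set
$$\rot(G,\alpha)=\lbrace \rot(\rho(\alpha)) \; | \;
\rho\in\Hom(G,\homeo^+(S^1))\rbrace\subset\R/\Z.$$
This set contains $0$ and is {\em symmetric}, i.e.\ invariant under
$\theta\mapsto-\theta$. A number $\theta$ is {\em forceable} if
$\lbrace 0,\pm\theta\rbrace$ is forced by a finitely presented group.

These notions are due to Calegari \cite{Cal}, who proved that countable groups
force exactly the closed symmetric sets containing $0$. He showed that every such
set is a decreasing intersection of sets forced by finitely presented groups, and
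he built many forceable numbers out of arithmetic Fuchsian groups and hyperbolic
trigonometry. He left open the problem of characterizing the sets forced by
finitely presented groups, and asked how forcing depends on smoothness.
In this paper we solve the first problem, and answer the second question in each
class $C^1,C^2,\dots,C^\infty$.

\subsection{Statement of results}

A subset of $\R/\Z$ is {\em effectively closed} if its complement is the union of
a computable list of open arcs with rational endpoints. A real number is
{\em computable} if some algorithm approximates it to any prescribed accuracy.
In \S 2--\S 4 we prove the following.

\begin{thmA}
A set $K\subset\R/\Z$ is forced by a finitely presented group if and only if it
contains $0$, is symmetric, and is effectively closed. The group can be chosen
locally indicable, and so that each point of $K$ is attained by a faithful action.
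\end{thmA}

\begin{corB}
A rotation number is forceable if and only if it is computable.
\end{corB}

So the forceable numbers are the reduction mod $\Z$ of a real closed field, which
contains $e$, $\pi$ and all real algebraic numbers.

One can force whole actions as well as single rotation numbers. Effective
closedness makes sense for sets of semi--conjugacy classes of actions
(definition~\ref{effective}), and it is again the only nontrivial obstruction.

\begin{thmC}
Let $\K$ be a set of semi--conjugacy classes of actions on $S^1$ of a finitely
presented group $\Gamma$. There is a finitely presented group $G\supset\Gamma$
whose actions restrict to precisely the classes in $\K$ if and only if $\K$
contains the trivial class, is invariant under reversal of orientation, and is
effectively closed. One can arrange that every action whose class is in $\K$
extends to $G$.
\end{thmC}

The main tool is a form of Higman's embedding theorem which respects actions on
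the circle (theorem~\ref{circle}). It has a further consequence. A real number is
{\em right--computable} if it is the infimum of a computable sequence of rationals.

\begin{corD}
For a real number $s\ge0$ the following are equivalent:
\begin{enumerate}
\item $s$ is right--computable;
\item $s$ is the stable commutator length of an element of a finitely presented group;
\item $s$ is the simplicial volume of a closed connected oriented $4$--manifold.
\end{enumerate}
\end{corD}

This settles the spectrum problem for stable commutator length in finitely
presented groups (see \cite[Question 5.48]{scl} and \cite{FFL}), and answers a
question of Heuer and L\"oh \cite[Question 1.1]{HL2}.

In \S 5 we turn to smoothness. Define $\rot^r(G,\alpha)$ as above, using only
actions by $C^r$ diffeomorphisms. A set is {\em analytic} (resp.\
{\em effectively analytic}, or $\Sigma^1_1$) if it is the projection of a closed
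(resp.\ effectively closed) subset of $\R/\Z\times\N^\N$. A number $\theta$ is
{\em hyperarithmetic} if $\lbrace\theta\rbrace$ is effectively analytic;
see \cite{Mos}.

\begin{thmE}
Let $r\in\lbrace1,2,\dots,\infty\rbrace$. The sets $\rot^r(G,\alpha)$ with $G$
countable (resp.\ finitely presented) are exactly the analytic (resp.\ effectively
analytic) symmetric sets containing $0$. In particular, the numbers which finitely
presented groups force among $C^r$ actions are exactly the hyperarithmetic ones.
\end{thmE}

Thus one derivative allows a finitely presented group to force much more, for
instance a number whose binary digits encode the halting problem, and further
derivatives make no difference.

\subsection{Earlier work}

Besides the problem itself, we take two devices from \cite{Cal}: conjugating an
element to its square to give it a fixed point, and using an element of order $3$
to record orientation. Rotation numbers of actions of particular groups are
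studied in \cite{CW,KKM,Lio}. Irrational stable commutator lengths in finitely
presented groups were found by Zhuang \cite{Zh}, and algebraic irrational ones by
Fournier-Facio and Lodha \cite{FFL}. Heuer \cite{Heu} determined the spectrum for
{\em recursively} presented groups. Heuer and L\"oh \cite{HL1,HL2} realized all
non--negative rationals and certain transcendental numbers as simplicial volumes.

The closest relatives of our embedding theorem are the Higman theorem for
right--orderable groups of Bludov and Glass \cite{BG}, and the realization of
computable reals in finitely presented lattice--ordered groups by Glass and Marra
\cite{GM}. Our proof uses Higman's theorem and his ``rope trick''
\cite{Hig,LS}, the infinite repetition argument of Anderson and Mather
\cite{And,Mat}, and a way of coding sequences by commutators found in
\cite{Gal,CF}. Theorem~E relies on the $C^1$ rigidity theorem of Bonatti,
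Monteverde, Navas and Rivas \cite{BMNR}, and on Minsky's coding of counter
machines by prime factorizations \cite{Min}.

\section{Effectively closed sets of actions}

\subsection{Translation numbers}

All actions preserve orientation, and $[f,g]=fgf^{-1}g^{-1}$. The {\em support}
of a homeomorphism is the open set of points that it moves. Arcs are proper
subsets of the circle, and $I\Subset J$ means that $I$ is closed and lies in the
interior of $J$. A group is {\em recursively presented} if it is given by
countably many generators and a computable list of relators.

Write $\HH=\homeo^+(S^1)$, and let $\HT$ be the group of homeomorphisms of $\R$
commuting with $Z(x)=x+1$. For $f\in\HT$ put $\|f\|=\sup|f(x)-x|$ and
$\tau(f)=\lim f^n(0)/n$. The translation number $\tau$ is conjugation invariant,
additive on commuting elements, and satisfies $|\tau(fg)-\tau(f)-\tau(g)|\le1$;
see \cite{Ghys}. It follows that lifts of commuting elements of $\HH$ commute.

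Call $f\in\HT$ {\em null} if $\tau(f)=0$, or equivalently if $f$ has a fixed
point. An element is null if and only if it is conjugate to its square; in that
case it has norm less than $1$, and the conjugator can be chosen null.

We say that $t$ {\em displaces} $I$ if the sets $t^nI$, $n\in\Z$, are pairwise
disjoint. If $I\Subset J$ are arcs, some $t$ supported in $J$ displaces $I$. For
$g$ supported in $I$ we then have
\begin{equation}\label{repeat}
g=[\hat g,t],\qquad\text{where }\ \hat g=\prod_{n\ge0}t^ngt^{-n}.
\end{equation}
Also, if $f,g$ are supported in $J$ and $\mu J\cap J=\emptyset$, then
\begin{equation}\label{four}
[f,g]=[[f,\mu],g],
\end{equation}
which is a product of four conjugates of $\mu$ and $\mu^{-1}$, in alternation.

\begin{lem}\label{products}
\begin{enumerate}
\item Every $f\in\HT$ with $|f(0)|<1$ is a product of two null elements, and
$Z^{\pm1}$ is a product of three.
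\item Every $g\in\HH$ can be written as $\nu_1\nu_2^{-1}\cdots\nu_7\nu_8^{-1}$,
where each $\nu_j$ is conjugate to the rotation through $1/3$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A null element can move a given point to any point at distance less than $1$.
Use one or two of them to move $0$ to its image; the remaining factor fixes $0$.

(2) Some element supported in a closed arc agrees with $g$ on a short arc. So $g$
is a product of two elements supported in closed arcs. Apply \eqref{repeat} and
\eqref{four} to each, noting that any closed arc is moved off itself by some
conjugate of the rotation.
\end{proof}

\subsection{Characters and Ghys' theorem}

Let $\Gamma$ be generated by $x_1,\dots,x_d$, and let $F$ be the free group on
these letters. Given an action $\rho$ of $\Gamma$, choose lifts of the generators
to get $\til\rho:F\to\HT$. We call $\chi=\tau\circ\til\rho\in\R^F$ a
{\em character} of $\rho$. Changing the lifts adds an element of $\Hom(F,\Z)$.

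Put $k(w)=\lfloor\til\rho(w)(0)\rfloor$. Then $k(w)\le\chi(w)\le k(w)+1$, and
\begin{equation}\label{cocycle}
c(v,w)=k(vw)-k(v)-k(w)
\end{equation}
descends to a cocycle on $\Gamma$ with values in $\lbrace0,1\rbrace$. Ghys'
theorem \cite[\S 6]{Ghys} says that $[c]\in H^2_b(\Gamma;\Z)$ is a complete
invariant of semi--conjugacy, and that the class of every
$\lbrace0,1\rbrace$--valued cocycle arises from an action. Since $\chi$ is the
homogenization of $k$, two actions are semi--conjugate if and only if they have
the same characters.

\begin{defn}\label{effective}
A {\em box} is a set
$\lbrace\chi\in\R^F \; | \; p_w<\chi(w)<q_w\text{ for all }w\in W\rbrace$, where
$W\subset F$ is finite and contains the generators, and $p_w<q_w$ are rational. A
set $\K$ of semi--conjugacy classes is {\em effectively closed} if there is a
computable list of boxes such that, for every character $\chi$ of every action
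$\rho$, the class of $\rho$ is in $\K$ exactly when $\chi$ is in none of the boxes.
\end{defn}

For $\Gamma=\Z$ this is the notion from the introduction. The following lemma is
an effective version of the compactness argument in \cite[\S 4.6]{Cal}.

\begin{lem}\label{necessary}
Let $\Gamma\to G$ be a homomorphism to a finitely presented group. Let $\K$ be the
set of classes of pullbacks of actions of $G$, and $\til\K\subset\R^F$ the set of
their characters. Then $\til\K$ is closed, and the boxes whose closures miss
$\til\K$ can be listed by an algorithm. In particular $\K$ is effectively closed.
\end{lem}
\begin{proof}
Let $F'\supset F$ be free on a finite generating set of $G$ which includes the
images of the $x_i$. Let $\mathcal S$ be the set of functions $k:F'\to\Z$ which
vanish at $1$ and at the generators, and for which \eqref{cocycle} takes values
in $\lbrace0,1\rbrace$ and depends only on the images of $v,w$ in $G$. Such a
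function has $|k(w)|\le|w|$. Thus $\mathcal S$ is cut out of a product of
explicit finite sets by a computable list of conditions, each involving finitely
many coordinates. The homogenization $\bar k$ satisfies
$$k(w^n)\le n\bar k(w)\le k(w^n)+1\qquad(n\ge1),$$
so it depends continuously on $k$. By Ghys' theorem,
$$\til\K=\lbrace\bar k|_F+\phi \; | \; k\in\mathcal S,\ \phi\in\Hom(F,\Z)\rbrace.$$
Since $\bar k(x_i)\in[0,1]$, only an explicit finite set of $\phi$ can contribute
to the closure of a given box. In particular $\til\K$ is closed. For each such
$\phi$, the function $\bar k|_F+\phi$ lies in the closed box if and only if the
interval $\phi(w)+[k(w^n),k(w^n)+1]/n$ meets $[p_w,q_w]$ for all $w\in W$ and
$n\ge1$. If no $k\in\mathcal S$ has this property, then by compactness finitely
many of the conditions are already inconsistent, and a search will find them.
\end{proof}

\section{Extending actions to finitely presented groups}

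\subsection{Infinite repetition}

\begin{lem}\label{swindle}
Let $\xi,\eta:L\to P$ be homomorphisms with commuting images, and suppose that
$\xi(g)\eta(g)=t\eta(g)t^{-1}$ for some $t\in P$ and all $g\in L$.
\begin{enumerate}
\item If $\hat P$ is a central extension of $P$ in which the preimages of $\xi(L)$
and $\eta(L)$ commute, then $\xi$ lifts to a homomorphism $L\to\hat P$.
\item In every action of $P$ on $S^1$, the group $\xi(L)$ has a global fixed point.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The element $\hat\xi(g)=[\hat t,\hat\eta(g)]$ lifts $\xi(g)$ and does not
depend on the choice of lifts $\hat t,\hat\eta(g)$. The identity
$[t,ab]=[t,a]\,a[t,b]a^{-1}$ shows that $\hat\xi$ is a homomorphism.

(2) We may take $P=\HH$ and $\hat P=\HT$. The product $\hat\xi(g)\hat\eta(g)$ is
conjugate to $\hat\eta(g)$ and its factors commute, so $\hat\xi(g)$ is null. Hence
the orbit of $0$ under $\hat\xi(L)$ is bounded, and its supremum is fixed.
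\end{proof}

\subsection{Actions on an arc}

\begin{prop}\label{arc}
Let $L$ be finitely generated and recursively presented. There are a finitely
presented group $P$ and a homomorphism $\xi:L\to P$ such that
\begin{enumerate}
\item every action of $L$ supported in a closed arc is the pullback of an action
of $P$ on $S^1$;
\item $\xi$ lifts to every central extension of $P$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $L=F/R$, with generators $g_1,\dots,g_d$. We first embed the double $F*_RF$
in a finitely presented left--orderable group. By Higman's theorem \cite{Hig}, $L$
embeds in a finitely presented group $Q$. Let $F'\supset F$ be free on a finite
generating set of $Q$ which includes the $g_i$. Mihailova's subgroup
$$M=\lbrace(u,v)\in F'\times F' \; | \; u=v\text{ in }Q\rbrace$$
is generated by the diagonal and the pairs $(r,1)$ with $r$ a defining relator of
$Q$. So $A=(F'\times F')*_M(F'\times F')$ is finitely presented. The folding map
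$A\to F'\times F'$ is injective on both factors, so its kernel is free, and $A$ is
left--orderable. Since $M\cap(F\times1)=R\times1$, the two copies of $F\times1$
generate a subgroup $D\cong F*_RF$. Call their generators $y_i$ and $y_i'$. There
is a homomorphism $\phi:D\to L$ with $\phi(y_i)=g_i$ and $\phi(y_i')=1$.

Obtain $P$ from $A$ by adding generators $s,t,x_i,u_i,v_i$ and the following
relations, in which $\xi_i=[u_i,v_i]$ and $\eta_i=tx_it^{-1}$:
\begin{gather*}
[x_i,A]=1,\qquad sy_is^{-1}=y_ix_i,\qquad sy_i's^{-1}=y_i',\\
x_i=\xi_i\eta_i,\qquad[u_i,\eta_j]=[v_i,\eta_j]=1.
\end{gather*}
Let $w\in R$. Conjugating $w(y)=w(y')$ by $s$ gives $w(y)w(x)=w(y')$, so $w(x)=1$.
Then $w(\eta)=1$, and $w(\xi)=1$ because $w(x)=w(\xi)w(\eta)$. So $g_i\mapsto\xi_i$
and $g_i\mapsto\eta_i$ define homomorphisms $\xi,\eta$ as in lemma~\ref{swindle}.
In a central extension of $P$, the map $u\mapsto[\hat u,\hat\eta_j]$ is a
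homomorphism from the centralizer of $\eta_j$ to the center, so it kills $\xi_i$.
Lemma~\ref{swindle} now gives (2).

For (1), let $\rho$ be supported in $I$, and choose arcs
$I\Subset I_1\Subset I_2\Subset I_3$. By \eqref{repeat} we can write
$\rho(g_i)=[u_i,v_i]$ with $u_i,v_i$ supported in $I_1$. Let $t$ be supported in
$I_2$ and displace $I_1$. Since $A$ is countable and left--orderable, it has an
action supported in $I_3$ for which the arcs $aI_2$, $a\in A$, are pairwise
disjoint. For a function $f:A\to L$ define the homeomorphism
$$\langle f\rangle=\prod_{a\in A}\ \prod_{n\ge0}at^n\rho(f(a))t^{-n}a^{-1}.$$
The factors have disjoint supports, $f\mapsto\langle f\rangle$ is a homomorphism,
and $b^{-1}\langle f\rangle b=\langle a\mapsto f(ba)\rangle$ for $b\in A$. Let
$x_i=\langle g_i\rangle$, where $g_i$ denotes a constant function. It commutes
with $A$. Using coset representatives, choose $f$ with $f(ba)=\phi(b)f(a)$ for all
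$b\in D$ and $a\in A$, and let $s=\langle f\rangle$. Then
$sbs^{-1}=b\langle\phi(b)\rangle$ for $b\in D$, which gives the relations
involving $s$. Finally, $\eta_i$ is $x_i$ with the factor $(a,n)=(1,0)$ removed.
So $x_i=\xi_i\eta_i$, and $\eta_i$ is the identity on $I_1$.
\end{proof}

\subsection{Actions on the circle}

A finitely presented group has actions with only finitely many Euler classes in
$H^2(\,\cdot\,;\Z)$, whereas a recursively presented group can have infinitely
many. So we cannot hope to extend all actions on the circle, and we work with
lifts instead.

\begin{thm}\label{circle}
Let $H$ be given by a recursive presentation, and let $C\in\N$. There are a
finitely presented group $G$ and a homomorphism $\iota:H\to G$ such that
\begin{enumerate}
\item if $\rho:H\to\HT$ sends every generator to an element of norm at most $C$,
then the induced action of $H$ on $S^1$ is the pullback of an action of $G$;
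\item $\iota$ lifts to every central extension of $G$. In particular, the pullback
of any action of $G$ on $S^1$ lifts to a homomorphism $H\to\HT$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\epsilon=1/100$. We construct homomorphisms $H\to H_1\to H_2\to H_3\to G$.
The groups do not depend on $\rho$, and at each stage we explain how a given
$\rho$ as in (1) extends.

{\em Step 1: small generators and short relators.} The set $\HT$ is convex, and
$\|p'p^{-1}\|=\sup|p'-p|$. By subdividing the segment from $\id$ to $\rho(h)$, we
can write $\rho(h)$, for each generator $h$, as a product of $100C$ elements of
norm at most $\epsilon$. So replace $h$ by a product of $100C$ new generators.

A relator now has the form $g_\ell\cdots g_1$, in the new generators and their
inverses. Fill it in by an $\ell\times\ell$ square grid. That is, add a generator
for each edge of the grid, and relations saying that the boundary of each small
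square is trivial, that the bottom, left and right edges are trivial, and that the
$i$th top edge equals $g_i$. These imply the old relator, which we discard. To
extend $\rho$, let $p_i=\rho(g_i\cdots g_1)$, label the vertex $(i,j)$ by
$\id+(j/\ell)(p_i-\id)$, and send an edge from $p$ to $p'$ to $p'p^{-1}$. As
$\|p_i\|\le\ell\epsilon$, this element has norm at most $\epsilon$. After adding
formal inverses, we get a recursively presented group $H_1$ whose relators are
positive words of length at most $4$, and whose generators have norm at most
$\epsilon$ under $\rho$.

{\em Step 2: cutting the circle.} From now on we let $\rho$ act on $S^1=\R/\Z$.
Let $g$ move points by at most $\epsilon$. Let $a(g)$ agree with $g$ on
$[-\epsilon,\epsilon]$, be the identity outside $[-3\epsilon,3\epsilon]$, and be
affine in between. Define $c(g)$ in the same way around $1/2$, and define $b(g)$
by $g=a(g)c(g)b(g)$. Then $b(g)$ moves points by at most $2\epsilon$, and is
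supported in the complement $X_b$ of the open $\epsilon$--neighborhoods of $0$ and
$1/2$. Let $X_a$ and $X_c$ be the closed $9\epsilon$--neighborhoods of $0$ and $1/2$.

The group $H_2$ has generators of three types $a,b,c$. For each generator $g$ of
$H_1$ there are generators $a(g),b(g),c(g)$. For each relator $g_1\cdots g_\ell$
of $H_1$ there are generators $a_1,\dots,a_\ell$, $b_*$ and $c_1,\dots,c_\ell$, of
the indicated types. Writing $v_i=b(g_1)\cdots b(g_i)$, we impose
\begin{gather*}
a_i=v_{i-1}a(g_i)v_{i-1}^{-1},\qquad c_i=v_{i-1}c(g_i)v_{i-1}^{-1},\\
b_*=a_1\cdots a_\ell,\qquad b_*c_1\cdots c_\ell v_\ell=1.
\end{gather*}
We also make every generator of type $a$ commute with every generator of type $c$.
Then $g\mapsto a(g)c(g)b(g)$ defines a homomorphism $H_1\to H_2$, and no relator
of $H_2$ involves all three types.

Extend $\rho$ using the first three formulas as definitions. Since $v_{i-1}$ moves
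points by at most $6\epsilon$, the $a_i$ are supported in $X_a$ and the $c_i$ in
$X_c$. So they commute, and the fourth formula follows from
$\rho(g_1\cdots g_\ell)=1$. The third formula shows that $b_*$ is the identity on
the $\epsilon$--neighborhood of $1/2$, and the fourth shows the same at $0$. Thus
the generators of each type are supported in the corresponding set $X_a$, $X_b$
or $X_c$.

{\em Step 3: nine generators.} Let $X$ be one of these three sets, and let
$h_0,h_1,\dots$ be homeomorphisms supported in $X$. Choose
$X\Subset X'\Subset X''$ inside the $\epsilon/2$--neighborhood of $X$. Let $t$ be
supported in $X'$ and displace $X$, and let $v$ be supported in $X''$ and displace
$X'$. With the notation of \eqref{repeat}, put
$f=\prod_{n\ge0}v^n\hat h_nv^{-n}$. Then
$$h_n=[v^{-n}fv^n,t]\qquad\text{for all }n\ge0.$$
Accordingly, take three letters $f,t,v$ for each type, and substitute this word
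for the $n$th generator of that type in the relators of $H_2$. This gives a
recursively presented group $H_3$ on nine generators, and $\rho$ extends to it.

{\em Step 4: finitely many relators.} For each pair of types, let $L$ be the group
on the six corresponding generators, with those relators of $H_3$ which involve
only these two types. Under $\rho$ it acts trivially near one of the points $0$,
$1/4$, $1/2$. Let $L\to P$ be given by proposition~\ref{arc}. Define $G$ to be the
free product of the three groups $P$, with the two images of each of the nine
generators identified. Then $G$ is finitely presented, $H_3$ maps to $G$, and (1)
holds by proposition~\ref{arc}(1).

Given a central extension of $G$, choose any lifts of the nine generators. By
proposition~\ref{arc}(2), the relators of each $L$ hold for some choice of lifts
of its six generators. These relators are words in the commutators
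$[v^{-n}fv^n,t]$, whose values do not depend on the lifts. So all relators of
$H_3$ hold for our choice. This proves (2); its last sentence follows by pulling
back the central extension $\HT\to\HH$.
\end{proof}

\section{Forcing actions and rotation numbers}

\subsection{Forcing integers}

We will store an action as a sequence of bits, each represented by a central
element. The next lemma, a case of the Milnor--Wood argument, makes this possible.

\begin{lem}\label{MW}
Let $f,g,h\in\HT$ be null, and suppose that $v=fgh$ commutes with $h$. If $u\in\HT$
commutes with $f$ and $g$, and $\tau(u)>0$, then $|\tau(v)|\le\tau(u)$.
\end{lem}
\begin{proof}
We have $\tau(v)=\tau(vh^{-1})=\tau(fg)$. Let $x$ be fixed by $g$. The set
$\Fix(f)$ is nonempty and $u$--invariant, so it meets both $[u^{-1}x,x]$ and
$[x,ux]$. Hence $u^{-1}x\le fg(x)\le ux$. As $fg$ commutes with $u$, it follows
that $u^{-n}x\le(fg)^nx\le u^nx$ for all $n\ge1$.
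\end{proof}

\subsection{Forcing families of actions}

\begin{prop}\label{dial}
Let $\K$ be an effectively closed set of classes of actions of a finitely presented
group $\Gamma$. There are a finitely presented group $G\supset\Gamma$ and
$\nu\in G$ with $\nu^3=1$ such that
\begin{enumerate}
\item whenever $\nu$ acts trivially, so does $\Gamma$;
\item the restrictions to $\Gamma$ of the actions of $G$ with $\rot(\nu)=1/3$ are
exactly the actions whose classes lie in $\K$.
\end{enumerate}
\end{prop}
\begin{proof}
We first write down a recursively presented group $H$. By a {\em null generator}
we mean a new generator, together with a second one conjugating it to its square.
Start with the generators $x_1,\dots,x_d$ of $F$, a central generator $z$, and a
generator $\nu$. Impose $\nu^3=z$, and set $z$ equal to a product of three null
generators. By a {\em bit} we mean a new central generator $e$, together with a
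relation setting $e^2z^{-1}$ equal to a product of three null generators. Now add
the following.

(a) For each $w\in F$, take bits $e_{w,j}$ for $|j|\le|w|$. Impose
$\prod_je_{w,j}=z$, and set $w\prod_je_{w,j}^{-j}$ equal to a product of two null
generators.

(b) Consider a box $(W,p,q)$ in the list defining $\K$, an integer $n\ge1$, and
integers $j_w$, $w\in W$, with $|j_w|\le|w^n|$ and $np_w<j_w<nq_w-1$. For each such
choice take bits $e_1,\dots,e_{|W|-1}$, and impose
$$\prod_{w\in W}e_{w^n,j_w}=e_1\cdots e_{|W|-1}.$$

Apply theorem~\ref{circle} to $H$ with $C=2$. To the resulting group add the
relation $z=1$, the relators of $\Gamma$, and for each $i$ a relation
$x_i=\nu_1\nu_2^{-1}\cdots\nu_7\nu_8^{-1}$, where the $\nu_j$ are conjugates of
$\nu$ by new generators. We get a finitely presented group $G_1$ and a
homomorphism $\Gamma\to G_1$ which satisfies (1).

Let $\rho$ be an action of $\Gamma$ whose class is in $\K$. Lift the generators so
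that they take $0$ into $[0,1)$, and let $\chi$ and $k$ be as in \S 2.2; then
$|k(w)|\le|w|$. Send $z$ to $Z$ and $\nu$ to the translation by $1/3$. Send
$e_{w,j}$ to $Z$ if $j=k(w)$, and to $\id$ otherwise. In (b) we cannot have
$j_w=k(w^n)$ for all $w\in W$, since then $\chi$ would lie in the box. So the
relation in (b) can be satisfied with each $e_i$ equal to $\id$ or $Z$.
Lemma~\ref{products}(1) supplies the null generators. We obtain a homomorphism
$H\to\HT$ in which all generators have norm at most $2$. By
theorem~\ref{circle}(1) and lemma~\ref{products}(2), $\rho$ extends to $G_1$ with
$\rot(\nu)=1/3$.

Conversely, take an action of $G_1$ with $\rot(\nu)=1/3$. By
theorem~\ref{circle}(2) it lifts to $H\to\HT$, and the restriction of $\tau$ to $F$
is a character $\chi$ of the action of $\Gamma$. Here $z$ acts as $Z^l$ for some
$l\equiv1\bmod3$. Lemma~\ref{MW} with $v=z$ and $u=Z$ gives $|l|\le1$, so $l=1$.

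Let $e$ be a bit. If $\tau(e)$ were not an integer, some $u=eZ^{-j}$ would have
$0<\tau(u)<1$, contradicting lemma~\ref{MW} with $v=z$. The same lemma with
$v=e^2z^{-1}$ and $u=Z$ gives $|2\tau(e)-1|\le1$. Hence $\tau(e)$ is $0$ or $1$.
Now $\tau$ is additive on central elements. By (a), for each $w$ there is exactly
one index $j=k(w)$ with $\tau(e_{w,j})=1$, and $|\chi(w)-k(w)|\le1$. Suppose that
$\chi$ lies in a box of the list. For large $n$ the integers $j_w=k(w^n)$ satisfy
the inequalities in (b). The left side of that relation then has translation
number $|W|$, and the right side at most $|W|-1$. This contradiction proves (2)
for $G_1$.

It remains to make $\Gamma$ embed. Choose $u$ of infinite order in $A_5*A_5$. Let
$\Gamma^*$ be the HNN extension of $\Gamma*A_5*A_5$ with stable letters
conjugating $u$ to each $x_iu$. Finite subgroups of $\HH$ are cyclic, so in any
action of $\Gamma^*$ the element $u$, and hence $\Gamma$, acts trivially. Embed
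$\Gamma$ diagonally in $G=G_1\times\Gamma^*$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The trivial action of $G$ gives the trivial class, and any action of $G$ can be
conjugated by a reflection. Together with lemma~\ref{necessary}, this shows that
the conditions are necessary. Conversely, take $G$ from proposition~\ref{dial}. In
any action, either $\nu$ is trivial, or $\rot(\nu)=1/3$ after possibly reversing
orientation. So $G$ has the required properties.
\end{proof}

Following \cite{Cal}, say that an action $\rho$ of $\Gamma$ is {\em forceable} if
the set consisting of the trivial class, the class of $\rho$, and its reverse can
be obtained as in Theorem~C.

\begin{cor}\label{single}
An action of a finitely presented group is forceable if and only if its characters
$\chi$ are computable, i.e.\ $\chi(w)$ can be computed from $w$ to any prescribed
accuracy.
\end{cor}
\begin{proof}
Put $\til\K=\lbrace0,\pm\chi\rbrace+\Hom(F,\Z)$. If $\chi$ is computable, we can
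list the boxes whose closures miss $\til\K$, and Theorem~C applies. Conversely,
suppose we can list these boxes, as in lemma~\ref{necessary}. Fix a box containing
$\chi$ whose closure contains no other point of $\til\K$. Given $w$, compute a
bound $M>|\chi(w)|$. For rationals $-M<p<q<M$, we have $p<\chi(w)<q$ if and only if
adding either of the constraints $[-M,p]$ and $[q,M]$ on the coordinate $w$ gives
a closed box which misses $\til\K$. So a search finds arbitrarily short intervals
containing $\chi(w)$.
\end{proof}

\subsection{Rotation numbers and faithful actions}

\begin{proof}[Proof of Theorem A and Corollary B]
Take $\Gamma=\Z$ in lemma~\ref{necessary}, Theorem~C and corollary~\ref{single}.
This proves everything except the last sentence of Theorem~A.

Let $K$ be forced by $(G_0,\alpha)$, where
$G_0=\langle x_1,\dots,x_d \; | \; r_1,\dots,r_l\rangle$ and $\alpha$ is a word in
the free group $F$ on the $x_i$. We use a construction in the style of Miller
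\cite{Mil}. Let a free group $B$ of rank $d+l$ act on $F*\langle u\rangle$, its
generators fixing $F$ pointwise and sending $u$ to $x_iux_i^{-1}$ and to $r_ju$
respectively. The group $E=(F*\langle u\rangle)\rtimes B$ is finitely presented
and locally indicable. Its subgroup $N=\langle u,B\rangle$ is finitely generated
and normal, and $E/N=G_0$. Define
$$P=\langle E\times E,\,t \; | \; t(g,g)t^{-1}=(1,g)\text{ for }g\in E\rangle,
\qquad G=E*_NP,$$
where $N$ is identified with $N\times1$. Both groups are finitely presented.

Map $P$ to $E^\Z\rtimes\Z$ by sending $t$ to the shift and $(g,h)$ to the sequence
$(\dots,1,1,g,h,h,\dots)$. This map is injective on $E\times E$, so its kernel is
free, and $P$ is locally indicable. The map $G\to P$ taking $E$ to $E\times1$ is
injective on both factors, so $G$ is locally indicable for the same reason.

Killing $P$ gives a map $G\to G_0$, so $K\subset\rot(G,\alpha)$. Conversely, in any
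action of $G$ the set $\Fix(N)$ is nonempty by lemma~\ref{swindle}(2). It is closed
and $E$--invariant, and $E$ acts on it through $G_0$. Extending affinely over the
complementary arcs gives an action of $G_0$ in which $\alpha$ has the same
rotation number. So $\rot(G,\alpha)=K$.

Finally, locally indicable groups are left--orderable. Given any action of $G$,
blow up an orbit, and let the stabilizer of an inserted interval act faithfully on
it. The new action is faithful and has the same rotation numbers.
\end{proof}

\subsection{Stable commutator length and simplicial volume}

Recall that $\scl(\alpha)$ is the limit of $\mathrm{cl}(\alpha^n)/n$, where
$\mathrm{cl}$ denotes commutator length. We use three known facts.

First, $\scl(\alpha)\ge|\tau(\rho(\alpha))|/2$ for every homomorphism $\rho$ to
$\HT$; this is the easy half of Bavard duality \cite{scl}. Second, a translation
by less than $2g-1$ in absolute value is a product of $g$ commutators in $\HT$
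\cite{EHN}. Third, if $G$ is finitely presented, $H_2(G;\R)=0$ and
$\alpha\in[G,G]$, then $48\scl(\alpha)$ is the simplicial volume of a closed
connected oriented $4$--manifold \cite[Theorem F]{HL1}.

\begin{proof}[Proof of Corollary D]
The implications (2)$\Rightarrow$(1) and (3)$\Rightarrow$(1) are proved in
\cite{Heu} and \cite{HL2}. By the third fact, it suffices to realize each
right--computable $s\ge0$ as $\scl(\alpha)$ in a finitely presented perfect group
with vanishing $H_2$.

Let $q_n$ be a computable sequence of rationals decreasing to $s$, and put
$g_n=\lceil nq_n\rceil+1$. Define
$$H=\Bigl\langle\alpha,\,a_{n,i},\,b_{n,i} \;\Big|\;
\alpha^n=\prod_{i=1}^{g_n}[a_{n,i},b_{n,i}]\text{ for }n\ge1\Bigr\rangle.$$
Then $\scl(\alpha)\le s$ in $H$, and so in every group to which $H$ maps. Since
$2ns<2g_n-1$, there is $\rho:H\to\HT$ sending $\alpha$ to the translation by $2s$.
Multiplying by powers of $Z$, we can give all $a_{n,i},b_{n,i}$ norm at most $2$.
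By theorem~\ref{circle}, the induced action on $S^1$ extends to a finitely
presented group $G$.

The $(2,3,7)$ triangle group is perfect, and has an action in which its generator
of order $3$ has rotation number $1/3$. For each generator $y$ of $G$, adjoin eight
copies of this group and a relation $y=\nu_1\nu_2^{-1}\cdots\nu_7\nu_8^{-1}$, where
the $\nu_j$ are their generators of order $3$. The resulting group $G^+$ is
finitely presented and perfect, and the action extends to it by
lemma~\ref{products}(2).

Let $\hat G$ be the universal central extension of $G^+$. It is finitely presented
and perfect, $H_2(\hat G;\Z)=0$, and the action lifts to $\hat G\to\HT$. By
theorem~\ref{circle}(2), the map $H\to G^+$ lifts to $\hat G$. The composition
$H\to\hat G\to\HT$ induces the same action on $S^1$ as $\rho$, so it agrees with
$\rho$ on $[H,H]$, which contains $\alpha$. By the first fact, the image of
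$\alpha$ in $\hat G$ has stable commutator length at least $s$, hence exactly $s$.
\end{proof}

\section{Forcing in higher regularity}

The actions built in \S 3 are not smooth, so Theorem~E needs a different
construction. We store sequences of real numbers in diffeomorphisms supported on a
row of intervals, and compute with them using affine maps. Smoothness at the end
of the row detects how fast a sequence decays, and this is what takes us beyond
closed sets.

\subsection{Rigid constants}

\begin{lem}\label{BS}
Let $a,b$ be $C^1$ diffeomorphisms of $S^1$ with $bab^{-1}=a^2$ and $\rot(b)=0$.
Then $b$ preserves each component $V$ of the support of $a$. There is a
topological coordinate $V\to\R$ in which $a(x)=x+1$ and $b(x)=2x$, and $b$ has
derivative $2$ at its fixed point in $V$.
\end{lem}
\begin{proof}
The set $\Fix(a)$ is nonempty, closed and $b$--invariant, so it contains a fixed
point of $b$. By \cite[Theorems 1.3 and 1.7]{BMNR}, a $C^1$ action of this
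Baumslag--Solitar group on a closed interval, with nonabelian image and no interior
global fixed point, is topologically conjugate to the affine one, and $b$ has
derivative $2$ at its interior fixed point. Apply this to each component of the
support of $\langle a,b\rangle$ on which $a$ is nontrivial.
\end{proof}

In this section $S^1=\R\cup\lbrace\infty\rbrace$. Let
$\Gamma_0=\mathrm{PGL}_2^+(\Z[1/2])$. It contains $\mathrm{PSL}_2(\Z[1/2])$ with
index $2$, so it is finitely presented \cite{Ser}. It is generated by
$$t(x)=x+1,\qquad m(x)=2x,\qquad\sigma(x)=-1/x.$$
It is transitive on $\Q\cup\lbrace\infty\rbrace$, and the stabilizer of $\infty$ is
$\langle t,m\rangle$.

\begin{lem}\label{constants}
In a $C^1$ action of $\Gamma_0$, either $\sigma$ and $t$ are trivial, or the action
is conjugate to the standard one by a homeomorphism, possibly reversing orientation.
\end{lem}
\begin{proof}
We have $\rot(t)=0$, and $\nu=\sigma t$ satisfies $\nu^3=1$. If $\sigma$ or $\nu$
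is trivial, then $t$ has finite order and is trivial, and then so is $\sigma=\nu$.
Otherwise we may assume $\rot(\nu)=1/3$.

Let $x\in\Fix(t)$, so that $\sigma x=\nu x$. Then $t=\sigma\nu$ maps the arc
$[\nu x,\nu^2x]$ into $[x,\nu x]$, taking $\nu^2x$ to $\nu x$. So $t$ has no fixed
point in $[\nu x,\nu^2x]$. If $y$ is another fixed point, then after possibly
exchanging $x$ and $y$ we have $y\in[x,\nu x]$, and hence
$\sigma y=\nu y\in[\nu x,\nu^2x]$. Therefore $\sigma\Fix(t)$ lies in a single
component $V$ of the support of $t$. This compact set is $m$--invariant, because
$\sigma m\sigma=m^{-1}$. So $m$ preserves $V$, and lemma~\ref{BS} shows that
$\Fix(t)$ is one point. Thus we may assume that $t$ and $m$ are standard, and that
$\sigma$ exchanges $0$ and $\infty$.

The orbit of $\infty$ now gives a $\Gamma_0$--equivariant map
$\phi:\Q\cup\lbrace\infty\rbrace\to S^1$ which is the identity on dyadic rationals.
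Every rational $x$ is fixed by a nontrivial dilation in $\langle t,m\rangle$, so
$\phi(x)\in\lbrace x,\infty\rbrace$. For dyadic $x\ne0$, the element $\sigma$ takes
$x$ to $\phi(-1/x)$, which cannot be $\infty$ and so equals $-1/x$. By continuity
$\sigma$ is standard.
\end{proof}

For finitely many integers $p\ge1$, adjoin a generator $m_p$ with
$m_ptm_p^{-1}=t^p$ and $[m_p,m]=1$. If $\Gamma_0$ acts in the standard way, then
$m_p$ fixes $\infty$ and $0$ and multiplies dyadic rationals by $p$, so
$m_p(x)=px$. Words in $\Gamma_0$ and the $m_p$ are called {\em constants}.

A {\em system} is a finite set of equations in constants and unknowns; it defines
a finitely presented group. A {\em solution} is an action of this group in which
the constants are standard, and which is topologically conjugate to a $C^1$ action.
Each unknown we introduce has an {\em intended value}. To {\em impose} a condition
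is to add equations, and perhaps auxiliary unknowns, with two properties: the
condition holds in every solution; and the intended values satisfy the equations.

\subsection{Controlling supports}

\begin{lem}\label{disjoint}
There is a system in $h,k$ and auxiliary unknowns such that $h$ and $k$ have
disjoint supports in every solution. If $h,k$ are $C^\infty$ and supported in
disjoint closed arcs, it can be satisfied with $C^\infty$ auxiliary unknowns.
\end{lem}
\begin{proof}
The equations say that $h=h_1\cdots h_8$ and $k=a_1\cdots a_8$; that each $h_j$ is
conjugate to its square; that $b_ia_ib_i^{-1}=a_i^2$, where
$b_i=(\mu_i\mu_i')^2$ and $\mu_i^2=\mu_i'^2=1$; and that each $h_j$ commutes with
each $a_i$ and $b_i$.

In a solution, $\mu_i\mu_i'$ is conjugate to its inverse, so $\rot(b_i)=0$. Also
$\rot(h_j)=0$, so $\rot(b_ih_j)=0$. By lemma~\ref{BS}, both $b_i$ and $b_ih_j$
preserve each component $V$ of the support of $a_i$. So $h_j$ preserves $V$. It
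commutes there with $x+1$ and $2x$, and so is the identity on $V$ (compare
\cite[Proposition 1.8]{BMNR}). Hence $h$ is the identity on the support of $k$.

For the converse, enlarge the two arcs to disjoint open arcs. The orientation
preserving affine group of $\R$ acts on an interval by $C^\infty$ diffeomorphisms
infinitely tangent to the identity at the ends; use the coordinate
$1/\log\log|x|$ near each end, as in \cite{Tsu}. Also, every compactly supported
$C^\infty$ diffeomorphism of an open arc is a product of two commutators of such
diffeomorphisms \cite[Theorem 1.18]{BIP}. By \eqref{four}, it is then a product of
eight elements, each a translation in a compactly supported copy of the affine
group. This provides the $h_j$ and $a_i$. Let $e$ be the dilation by $\sqrt2$ in
the copy containing $a_i$. Let $\mu_i'$ be a smooth involution of $S^1$ taking the
support of this copy to a disjoint compact subarc of the same open arc, and put
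$\mu_i=e\mu_i'e^{-1}$. Then $b_i$ is compactly supported in that open arc, and acts
as $e^2$ on the support of $a_i$.
\end{proof}

\begin{lem}\label{agree}
Let $W$ be a closed arc or a point. If the intended values of two words are
$C^\infty$ and agree near $W$, we can impose that the words agree on $W$, using
auxiliary unknowns with $C^\infty$ intended values.
\end{lem}
\begin{proof}
It suffices to treat a word $h$ and the identity. First let $W$ be a rational point
or $\infty$. Impose that $h$ and $\gamma h\gamma^{-1}$ have disjoint supports,
where $\gamma$ is a high power of a parabolic constant fixing $W$. This makes $h$
fix $W$.

In general, after conjugating by a constant and enlarging $W$ slightly, we may
assume $W=[p,q]$ with $p<q$ dyadic. Take an unknown $k$ whose intended value is
smooth, supported in a small neighborhood of $W$, and equal to $x+q-p$ near $p$.
By the first case we can impose $k(\infty)=\infty$ and $k(p)=q$. Then $k$ has no
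fixed point in $W$. Now impose that $h$ and $k$ have disjoint supports.
\end{proof}

Let $\delta$ be a small power of $2$, to be fixed in \S 5.4. Put
$\epsilon=\delta/16$, $U=(-\delta,\delta)$ and $U_n=U+n$. The vector field equal to
$2^{-x}\partial_x$ for $x\gg0$ and to $0$ for $x\ll0$ is smooth at $\infty$, and
$t$ doubles it there. Using this field and its mirror image as local models, choose
a smooth vector field $Y$ which is positive on $U$ and zero elsewhere, equals
$\epsilon\partial_x$ on $[-\delta/2,\delta/2]$, and near $\pm\delta$ is doubled by
a parabolic constant $\gamma_\pm$ fixing $\pm\delta$. Let $Y^s$ be its flow. For a
sequence $s=(s_n)_{n\ge0}$ put
$$g_s=\prod_{n\ge0}t^nY^{s_n}t^{-n}.$$
In the coordinate $-1/x$, the arc $U_n$ has length comparable to $n^{-2}$, and the
maps $t^n:U\to U_n$, rescaled to unit size, converge smoothly to an affine map. So
for bounded $s$ the $i$th derivative of $g_s-\id$ on $U_n$ is $O(|s_n|n^{2i-2})$.
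Therefore, for finite $r\ge1$,
\begin{equation}\label{smooth}
g_s\text{ is a $C^r$ diffeomorphism if }s_n=o(n^{2-2r}).
\end{equation}

\begin{lem}\label{comb}
Let $k,c$ be unknowns with intended values $Y^1$ and $g_{(2^{-n})}$. We can impose
that $k$ has support $U$ and equals $x+\epsilon$ on $[0,4\epsilon]$, that $c$ has
support $\bigcup_{n\ge0}U_n$, and that $c^{2^{n+1}}=t^nk^2t^{-n}$ on $U_n$.
\end{lem}
\begin{proof}
By lemma~\ref{agree}, impose $k=x+\epsilon$ on $[0,4\epsilon]$, and
$\gamma_\pm k\gamma_\pm^{-1}=k^2$ on small closed neighborhoods $N_\pm$ of
$\pm\delta$. Choose closed arcs $W_0\subset U$ and
$W_1\subset S^1-\overline U$, with $\infty\in W_1$, so large that every point
other than $\pm\delta$ is joined to the arc on its own side by a chain of steps
$x\leftrightarrow\gamma_\pm^{-1}x$ with $x\in N_\pm$. Impose $k=\id$ on $W_1$. Then
$\Fix(k^2)=\Fix(k)$, so these steps preserve membership in $\Fix(k)$.

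To get support exactly $U$, it remains to exclude fixed points in $W_0$. Choose a
dyadic $p\in U$ to the left of $W_0$, an integer $l$ with $Y^l(p)$ to the right of
$W_0$, and a dyadic $q$ close to $Y^l(p)$. There is a smooth $j$ supported near $p$
with $Y^lj=x+q-p$ near $p$. Treating $j$ as an unknown, impose $j=\id$ on $W_0$ and
at $\infty$, and $k^lj(p)=q$. Then $k^lj$ has no fixed point in $[p,q]$, so $k$ has
none in $W_0$.

Finally, let $I_n=[n-1/2,n+1/2]$. Impose $c=\id$ on $I_{-1}$, and add the equation
$c^2=k^2tct^{-1}$. By induction, $c=\id$ on $I_n$ for $n<0$, $c^2=k^2$ on $I_0$,
and $c^2=tct^{-1}$ on $I_n$ for $n>0$.
\end{proof}

\subsection{Registers}

We single out some unknowns, including $c$ and $k$, as {\em registers}, and add
equations saying that all registers commute. The intended value of a register is
always some $g_s$.

In a solution, a register $g$ permutes the $U_n$, preserving their cyclic order.
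Only $U_0$ has no immediate predecessor, so $g$ preserves each $U_n$. Choose a
coordinate on $U$ in which $k$ is the unit translation. The restriction of
$t^{-n}gt^n$ to $U$ commutes with $k^2$, so it has a translation number $s_n(g)$.
Each $s_n$ is additive on the group generated by the registers, and
$s_n(c)=2^{-n}$. For intended values, $s_n(g_s)=s_n$.

\begin{lem}\label{operations}
Each of the following conditions on registers can be imposed, provided that the
intended values satisfy it:
\begin{enumerate}
\item a linear relation with integer coefficients between their sequences;
\item $s_n(g')=s_{n-1}(g)$ for $n\ge1$, where the intended value of $s_0(g')$ is $0$;
\item $s_n(g')s_{pn+q}(g)=0$ for all $n\ge0$, where $p\ge1$ and $q\ge0$ are integers
and $(2p+2)\delta<1$;
\item $g(n)\ge n$, and hence $s_n(g)\ge0$, for all $n\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), set the corresponding product of registers equal to $1$. For (2), use
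$g'=tgt^{-1}$.

Say that two intervals {\em cross} if they meet and neither contains the other. If
$f$ and $f'$ commute, a component of the support of $f$ cannot cross one for $f'$.
Otherwise $f$ or $f^{-1}$ would move an endpoint of the second, which is fixed by
$f'$, into its interior.

For (3), let $\gamma(x)=p(x+\delta)+q$ and use $[g,\gamma g'\gamma^{-1}]=1$. The
interval $\gamma U_n$ crosses $U_{pn+q}$ and meets no other $U_l$. So the intended
values have disjoint supports. In a solution, $s_n(g')\ne0$ makes $U_n$ a component
of the support of $g'$, and likewise for $g$; so (3) holds.

For (4), let $c_+$ and $c_-$ be the conjugates of $c$ by the translations by
$\pm\delta$. Their supports have components $(n,n+2\delta)$ and $(n-2\delta,n)$
respectively. Use $[gc_+g^{-1},c_-]=1$. The intended values again have disjoint
supports. If $g(n)<n$ in a solution, the image of $(n,n+2\delta)$ under $g$ crosses
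$(n-2\delta,n)$, which is impossible.
\end{proof}

The next lemma is a converse to \eqref{smooth}.

\begin{lem}\label{decay}
Suppose that a solution is conjugate to a $C^r$ action, $1\le r<\infty$, and that
$1\ge s_0(g)\ge s_1(g)\ge\dots>0$ for some register $g$. Then $s_n(g)=o(n^{2-2r})$.
\end{lem}
\begin{proof}
Measure lengths and derivatives in the coordinate in which the action is $C^r$.
Put $J_n=[n-\delta,n+r]$. The fixed points of $g$ accumulate at $\infty$, so
$g-\id$ vanishes there to order $r$. As $J_n$ contains at least $r$ fixed points,
Rolle's theorem shows that $g$ moves points of $J_n$ by $o(|J_n|^r)$.

The constant $x+\epsilon$ has derivative $1$ at $\infty$, since $m$ conjugates it
to its square. So $[n,n+\epsilon]$ has length comparable to $|J_n|$. For
$l=\lceil3/s_n(g)\rceil$, the element $g^lt^nk^{-2}t^{-n}$ has positive translation
number on $U_n$, so $g^l(n)>n+2\epsilon$. Comparing the two estimates gives
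$$s_n(g)\le4/l=o(|J_n|^{r-1}).$$
This proves the lemma for $r=1$.

Let $r\ge2$. By lemma~\ref{BS} and the relation $\sigma m\sigma=m^{-1}$, the
derivative of $m$ at $\infty$ is $1/2$. Since $m$ is $C^2$, the arc $[2^j,\infty]$
has length $O(2^{-j})$. Hence $|J_n|=O(4^{-j})$ for some $n\in[2^j,2^{j+1}]$. By
monotonicity $s_{2^{j+1}}(g)=o(4^{-j(r-1)})$, and the lemma follows.
\end{proof}

\subsection{Computation}

A register $g$ {\em represents} a set $X\subset\N$ if $s_n(g)=2^{-n}1_X(n)$. We can
impose that $g$ represents some set, by taking a register $g'$ with $gg'=c$ and
$s_n(g)s_n(g')=0$; then $g'$ represents the complement. The register $k$ represents
$\lbrace0\rbrace$. Given $X$ and $X'$, we obtain $X\cap X'$ from the linear
relation $1_X+1_{X'}=2\cdot1_{X\cap X'}+1_{X\triangle X'}$. We obtain
$\lbrace n \; | \; pn+q\in X\rbrace$ from two uses of lemma~\ref{operations}(3).

It follows that we can impose any {\em rule}, by which we mean a statement that a
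given Boolean combination of conditions $pn+q\in X$ holds for all $n\ge0$. This
includes the statements $q\in X$ and $q\notin X$. By lemma~\ref{operations}(1)--(3)
we can also impose that a linear relation between $n$th and $(n-1)$st terms of
registers holds for all $n$ in a represented set. The rules below involve finitely
many $p$ and do not depend on $\delta$; we fix $\delta$ so that $(2p+2)\delta<1$
for all of them.

\begin{lem}\label{machine}
Let $\mathcal C\subset2^\N\times2^\N$ be effectively closed. There are finitely many
rules, on sets $P,A,B$ and some auxiliary sets, which can be satisfied if and only if
$$P=\lbrace2^j \; | \; j\ge0\rbrace,\quad A=\lbrace2^j \; | \; a_j=1\rbrace,\quad
B=\lbrace2^j \; | \; b_j=1\rbrace$$
for some $(a,b)\in\mathcal C$.
\end{lem}
\begin{proof}
The rules $0\notin P$, $1\in P$, $2n+3\notin P$ and $(2n\in P\Leftrightarrow n\in P)$
define $P$. Require $A,B\subset P$.

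Take a counter machine with oracles $a,b$ which, started with empty counters, halts
if and only if $(a,b)\notin\mathcal C$. Its instructions increment a counter, test
a counter for zero and decrement it if possible, or branch on $a_j$ or $b_j$, where
$j$ is the value of the first counter. Encode the counters as the exponents of
distinct primes in an integer $n$, using the prime $2$ for the first \cite{Min}.
Let $A'$ agree with $A$ on $P$ and satisfy $(pn\in A'\Leftrightarrow n\in A')$ for
the odd primes $p$ in use. Define $B'$ similarly.

Take a set $Q_i$ for each instruction $i$, whose successors we call $i'$ and $i''$.
An increment gives the rule $n\in Q_i\Rightarrow pn\in Q_{i'}$. A test gives
$pn\in Q_i\Rightarrow n\in Q_{i'}$, and
$pn+q\in Q_i\Rightarrow pn+q\in Q_{i''}$ for $0<q<p$. A branch on $a$ gives
$Q_i\cap A'\subset Q_{i'}$ and $Q_i-A'\subset Q_{i''}$, and similarly for $b$.
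Finally require $1\in Q_{\rm start}$ and $Q_{\rm halt}=\emptyset$. The other rules
make the $Q_i$ contain all configurations of the run, and are satisfied if they
contain nothing else. So the last rule can be met exactly when the machine never
halts.
\end{proof}

\subsection{Analytic sets of rotation numbers}

\begin{proof}[Proof of Theorem E]
The $C^r$ actions of a countable group form a Polish space on which $\rot(\alpha)$
is continuous, so $\rot^r(G,\alpha)$ is analytic. If $G$ is finitely presented, code
an action by the values of the generators at rational points. It is an arithmetical
condition that a code defines a $C^r$ action with $\rot(\alpha)=\theta$. So
$\rot^r(G,\alpha)$ is effectively analytic.

Conversely, let $K$ be effectively analytic and symmetric, with $0\in K$. For
$a\in2^\N$ put
$$y(a)=\sum_{j\ge0}a_j2^{-j-1},\qquad\theta(a)=\frac{\arccos(2y(a)-1)}\pi.$$
The map $\theta:2^\N\to\R/\Z$ is computable and onto, so $\theta^{-1}(K)$ is
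effectively analytic. Identify $\N^\N$ with the binary sequences having infinitely
many ones. Then there is an effectively closed $\mathcal C$ such that
$\theta(a)\in K$ if and only if $(a,b)\in\mathcal C$ for some $b$ with infinitely
many ones. Start with the system of lemma~\ref{comb}, and impose the rules of
lemma~\ref{machine}. A solution then determines some $(a,b)\in\mathcal C$.

{\em Forcing infinitely many ones.} Take a register $w$, and impose $s_0(w)=1$ and
the following recursion. If $r$ is finite, the ratio $s_n(w)/s_{n-1}(w)$ is
$4^{1-r}2^{-b_j}$ when $n=2^j$, and $1$ otherwise. Then $n^{2r-2}s_n(w)$ is
comparable to $2^{-(b_0+\dots+b_j)}$, where $j=\lfloor\log_2n\rfloor$. So
$s_n(w)=o(n^{2-2r})$ if and only if $b$ has infinitely many ones.

If $r=\infty$, the ratio is $1/2$ when $n$ lies in
$B''=\lbrace2^j3^i \; | \; b_j=1,\ i\ge0\rbrace$, and $1$ otherwise. This set is
defined by rules: it omits $0$, agrees with $B$ on integers prime to $3$, and
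satisfies $(3n\in B''\Leftrightarrow n\in B'')$. If $b$ has finitely many ones,
$B''$ has $O(\log n)$ elements below $n$; otherwise this count divided by $\log n$
tends to infinity. So $s_n(w)$ decays faster than every power of $n$ if and only if
$b$ has infinitely many ones.

In either case, lemma~\ref{decay} shows that $\theta(a)\in K$ in every solution
which is conjugate to a $C^r$ action.

{\em Reading the digits.} Take a register $v$, and write $s_n(v)=2^{-n}y_n$. Impose
$0\le y_n\le1$ by applying lemma~\ref{operations}(4) to $v$ and $cv^{-1}$. For
$n\ge1$ impose
$$y_n=2y_{n-1}-1_A(n)\ \text{ if }n\in P,\qquad y_n=y_{n-1}\ \text{ if }n\notin P.$$
These conditions hold for exactly one sequence, and it has $y_0=y(a)$.

Take an unknown $\beta$ with intended value $x+\epsilon y(a)$, and add the equations
$[\beta,t]=1$ and $m\beta m^{-1}=\beta^2$. In a solution
$\beta(x)=2^{-j}\beta^{2^j}(2^jx)$, and letting $j\to\infty$ shows that $\beta$ is a
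translation $x+\epsilon y$. By lemma~\ref{agree}, impose $\beta=v$ on
$[0,2\epsilon]$. We have $v(0)\ge0$, and $v(0)<k^2(0)=2\epsilon$ because $y_0<2$;
so $0\le y<2$. Choose the coordinate on $U$ in which $k$ is the unit translation to
be $x/\epsilon$ on $[0,4\epsilon]$. In this coordinate $v$ is the translation by $y$
on $[0,2]$, and hence everywhere, since it commutes with $k^2$. Thus $y=y_0=y(a)$.

{\em Conclusion.} Let $G$ be the finitely presented group defined by all these
equations, and put $\alpha=\sigma\beta^{4/\epsilon}t^{-2}$. In a solution, $\alpha$
is the M\"obius transformation $x\mapsto-1/(x+4y(a)-2)$. It has trace
$2\cos\pi\theta(a)$, and so rotation number $\pm\theta(a)$.

By lemma~\ref{constants}, a $C^r$ action of $G$ is either conjugate to a solution,
or trivial on $\sigma$ and $t$. In the first case $\rot(\alpha)\in K$. In the second,
$\alpha$ is a power of $\beta$, which is conjugate to its square, so
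$\rot(\alpha)=0$. Conversely, given $\theta(a)\in K$, choose $b$ with infinitely many
ones and $(a,b)\in\mathcal C$, and give all unknowns their intended values. These
are $C^\infty$, except perhaps for $w$ and the registers formed linearly from $w$
and its shift, which are $C^r$ by \eqref{smooth}. This action and its reverse give
$\pm\theta(a)$. Hence $\rot^r(G,\alpha)=K$.

An arbitrary analytic set is effectively analytic relative to some oracle
$o\in2^\N$. Give the machine of lemma~\ref{machine} a third oracle, and prescribe
the corresponding set by countably many rules $q\in X$ or $q\notin X$. These use
only $p=1$, and the same proof produces a countable group.

Finally, a point of a finite effectively analytic set can be isolated by a rational
arc. So $\lbrace0,\pm\theta\rbrace$ is effectively analytic if and only if $\theta$
is hyperarithmetic.
\end{proof}

\begin{rmk}
The proof uses bump functions, and does not apply to real analytic actions. We also
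do not know whether every computable $\theta$ is forced by a finitely presented pair
with $\rot(G,\alpha)=\rot^\infty(G,\alpha)=\lbrace0,\pm\theta\rbrace$, since
Theorems~A and~E use different groups.
\end{rmk}

\end{document}
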